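\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\mc}{\mathcal}

\title{Large value estimates for Dirichlet polynomials above the threshold $N^{2/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound how often a Dirichlet polynomial of length $N$ with bounded coefficients is large on an interval of length $T\in[N^2,N^3]$. The bound improves on the mean value theorem for values as small as $N^{2/3+\e}$. The previous threshold, due to Guth and Maynard, was $N^{7/10+\e}$. We deduce new cases of Montgomery's mean value conjecture, and the zero density exponent $9/4$. The proof turns a weighted mean value into a congruence problem and applies the large sieve.
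\end{abstract}

\maketitle

\section{Introduction}

This paper is about the large values of Dirichlet polynomials
\begin{equation}\label{defD}
D(t)=\sum_{N<n\le 2N}b_nn^{it},\qquad |b_n|\le 1 .
\end{equation}

\begin{definition}
We let $R(N,T,V)$ be the largest cardinality of a $1$-separated set $W\subset[0,T]$ for which some $D$ as in \eqref{defD} satisfies $|D(t)|\ge V$ for all $t\in W$.
\end{definition}

The model estimate is the mean value theorem, which is a form of orthogonality. Writing $\lessapprox$ for an inequality up to a factor $C_\e T^\e$, it gives
\begin{equation}\label{mvt}
R(N,T,V)\lessapprox (N^2+TN)V^{-2}.
\end{equation}
It can also be applied to powers of $D$. When $N^2\le T\le N^3$, the square and the cube give
\begin{equation}\label{powers}
R(N,T,V)\lessapprox\min\{TN^2V^{-4},\,N^6V^{-6}\}.
\end{equation}
Our main result is the following improvement.

\begin{theorem}\label{mainthm}
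Suppose $N\ge2$, $N^2\le T\le N^3$ and $V\ge1$. Then
\begin{equation}\label{maineq}
R(N,T,V)\lessapprox \frac{N^4}{V^4}+\frac{T^{1/2}N^{9/2}}{V^6}+\frac{T^{1/2}N^6}{V^8}
+\min\Big\{\frac{T^{2/3}N^{16/3}}{V^{23/3}},\,\frac{T^{2/5}N^6}{V^{38/5}}\Big\}.
\end{equation}
In particular, if $\sigma\le 3/4$ and $N^2\le T\le \min\{N^3,N^{4-2\sigma}\}$, then
\begin{equation}\label{simpleeq}
R(N,T,N^\sigma)\lessapprox T^{1/2}N^{6-8\sigma}.
\end{equation}
\end{theorem}

Inequality \eqref{simpleeq} is stronger than \eqref{powers} when $N^{8-8\sigma}<T\le N^{4-2\sigma}$. This range is nonempty exactly when $\sigma>2/3$. At $T=N^{4-2\sigma}$, where the two bounds in \eqref{powers} agree, we save a factor $N^{3\sigma-2}$.

The methods of Hal\'asz, Montgomery, Huxley and Jutila improve on orthogonality only for $\sigma>3/4$. Guth and Maynard \cite{GM} lowered this threshold to $7/10$ by proving
\begin{equation}\label{gm}
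R(N,T,V)\lessapprox N^2V^{-2}+N^{18/5}V^{-4}+TN^{12/5}V^{-4}.
\end{equation}
The refined form of their estimate (see also \cite{CGL}), applied to $D^2$, gives \eqref{simpleeq} for $T\le N^{12/5}$. So the new part of Theorem \ref{mainthm} is the range $T>N^{12/5}$. For $\sigma\le7/10$ we know of no published bound better than \eqref{powers}; the survey \cite{Guth} describes this barrier. The limiting case in the applications of \cite{GM} is $\sigma=7/10$ and $T=N^{13/5}$. There \eqref{powers} and \eqref{gm} give $N^{9/5}$, and Theorem \ref{mainthm} gives $N^{17/10}$.

The proof starts, as in the Hal\'asz--Montgomery method and in \cite{GM}, from a matrix attached to the set $W$ of large values. We take the polynomial $F$ of length $N^2$ that is most concentrated on $W$. Since $|D|\ge V$ on $W$, the mean square of $DF$ is large. Expanding it gives a sum over the solutions of
\[
ay-qn=h,\qquad a,q\sim N,\quad y,n\sim N^2,\quad |h|\lesssim N^3/T .
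\]
The coefficients of $F$ are superpositions of the functions $n^{-it}$ with $t\in W$. So for fixed $t$ the variable $n$ can be summed out, which leaves the congruence $ay\equiv h \pmod q$. The modulus has the size of the square root of the length of $F$, and at this size the large sieve loses nothing.

Several ingredients are borrowed. Guth and Maynard use $|D|^2$ as a majorant for $W$ in their bound for additive energy. Treating a bilinear congruence by multiplicative characters and the large sieve is the standard approach to estimates of Bombieri--Vinogradov type \cite[Chapter 17]{IK}. Our eighth moment bound for character sums is a version of Huxley's \cite{Hux70}. The new step is to combine the majorant with a test polynomial of length $N^2$, so that these tools apply.

\subsection{$L^p$ estimates for Dirichlet polynomials}

Our starting point was the paper of Fu, Guth and Maldague \cite{FGM}, which was motivated by the following conjecture \cite{Mon71,Mon94}.

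\begin{conjecture}[Montgomery]\label{montconj}
For every $p\ge2$ and every $D$ as in \eqref{defD},
\begin{equation}\label{monteq}
\int_0^T|D|^p\lessapprox N^p+TN^{p/2}.
\end{equation}
\end{conjecture}

The conjecture is known when $p$ is an even integer. Bourgain showed that it is at least as hard as a form of the Kakeya problem \cite{Bou91}. In \cite{FGM}, decoupling gives sharp estimates for polynomials with $N^{1/2}$ terms, using only the convexity of the frequencies. Theorem \ref{mainthm} gives estimates for polynomials with $N$ terms.

\begin{corollary}\label{Lpcor}
Suppose $4\le p\le6$ and $N^2\le T\le N^{8/3}$. Then
\begin{equation}\label{Lpeq}
\int_0^T|D|^p\lessapprox N^4\sup_{[0,T]}|D|^{p-4}+T^{\frac32-\frac p8}N^{p-2}.
\end{equation}
In particular \eqref{monteq} holds for $T\le N^{16/(12-p)}$.
\end{corollary}

The last statement is new for $16/3<p<6$, where \eqref{gm} gives the smaller range $T\le N^{(3p+8)/10}$. For $p=6$, \eqref{Lpeq} is an inverse theorem: if $T\le N^{8/3-\e}$, the sixth moment can be as large as $N^{6-o(1)}$ only when $D$ takes a value of size $N^{1-o(1)}$.

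\subsection{Zero density estimates}

Let $\mc N(\sigma,T)$ count the zeros $\beta+i\gamma$ of $\zeta(s)$ with $\beta\ge\sigma$ and $|\gamma|\le T$.

\begin{theorem}\label{zdthm}
We have
\begin{align}
\mc N(\sigma,T)&\lessapprox T^{\frac94(1-\sigma)} &&\text{for } 1/2\le\sigma\le1,\label{zd1}\\
\mc N(\sigma,T)&\lessapprox T^{2(1-\sigma)} &&\text{for } 17/22\le\sigma\le1.\label{zd2}
\end{align}
\end{theorem}

The exponent $9/4$ improves on Huxley's $12/5$ \cite{Hux72} and on the $30/13$ of Guth and Maynard. The range in \eqref{zd2} improves on Bourgain's $\sigma\ge25/32$ \cite{Bou00}.

\begin{corollary}\label{primecor}
Fix $\e>0$. If $x^{5/9+\e}\le y\le x$, then $\sum_{x<n\le x+y}\Lambda(n)=(1+o(1))y$ as $x\to\infty$.
\end{corollary}

The corresponding exponent in \cite{GM} is $17/30$. These two applications should be read with recent announcements in mind. A zero-free half-plane $\mathrm{Re}\,s>7/8$ is claimed in \cite{OAI}, and Pintz \cite{Pintz} reports an announced, formally verified proof of the Riemann hypothesis. We have not checked these arguments and we do not use them. The Riemann hypothesis supersedes Theorem \ref{zdthm} and Corollary \ref{primecor}. Through the Hal\'asz--Montgomery method it also supersedes Theorem \ref{mainthm} for $V\ge N^{3/4+\e}$. It is not known to imply Theorem \ref{mainthm} for $V\le N^{3/4}$, or Corollary \ref{Lpcor}. Those statements concern arbitrary coefficients, and they are the main content of this paper.

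Section \ref{prelimsec} collects facts about Dirichlet polynomials and character sums. In Section \ref{normsec} we state an operator norm estimate (Proposition \ref{mainprop}) and derive Theorem \ref{mainthm} and Corollary \ref{Lpcor} from it. Sections \ref{congsec} and \ref{proofsec} prove that estimate. Section \ref{zdsec} treats the zeta function, and Section \ref{discsec} discusses the limits of the method.

\vspace{3mm}
\noindent{\bf Notation.} We write $A\lesssim B$ if $|A|\le CB$ for an absolute constant $C$, and $A\sim B$ if $A\lesssim B\lesssim A$. We write $A\lessapprox B$ if $|A|\le C_\e T^\e B$ for every $\e>0$, where always $N\le T^{O(1)}$. In Sections \ref{prelimsec}--\ref{proofsec} we assume that $N^2\le T\le N^3$ and, as we may, that $N$ is large. The Euler and M\"obius functions are $\varphi$ and $\mu$. The symbol $\sum_{\chi\sim Q}$ is the sum over all primitive characters $\chi$ whose conductor lies in $(Q,2Q]$. We use the divisor bound and the bound $1/\varphi(n)\lessapprox 1/n$ freely.

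\section{Locally constant property and character sums}\label{prelimsec}

\subsection{Locally constant property}

Let $f$ be a smooth function on $(0,\infty)$. Cutting $f$ off and applying Fourier inversion in $\log x$, we find a Schwartz function $\kappa$ with $f(x)=\int\kappa(\tau)x^{i\tau}d\tau$ for $x\in[1/2,10]$. So if $G(t)=\sum_{X/2\le m\le10X}\gamma_mm^{it}$, then
\begin{equation}\label{locconst}
\sum_m\gamma_mf(m/X)m^{it}=\int_\R\kappa(\tau)X^{-i\tau}G(t+\tau)\,d\tau .
\end{equation}

It is convenient to work with points near which $D$ does not become much larger.

\begin{definition}
A point $t$ is a \emph{peak of height $V$} for $D$ if $|D(t)|\ge V$ and $|D(t+\tau)|\le 2V(1+|\tau|)$ for all $\tau\in\R$.
\end{definition}

\begin{lemma}\label{peaklem}
Let $W_0\subset[0,T]$ be nonempty and $1$-separated, with $|D|\ge V_0\ge1$ on $W_0$. Then there are $V\ge V_0$ and a $1$-separated set $W\subset[-2T,2T]$ of peaks of height $V$ such that $|W_0|\lessapprox (V/V_0)|W|$.
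\end{lemma}

\begin{proof}
For $t\in W_0$ choose $t'\in\R$ maximizing $|D(t')|/(1+|t'-t|)$. Then $|D(t')|\ge V_0(1+|t'-t|)$, and so $|t'-t|\le2N\le T$. For every $\tau$,
\[
|D(t'+\tau)|\le|D(t')|\,\frac{1+|t'+\tau-t|}{1+|t'-t|}\le|D(t')|(1+|\tau|).
\]
By dyadic pigeonholing there is $V\ge V_0$ such that $V\le|D(t')|<2V$ for $\gtrsim|W_0|/\log N$ of the points $t$. The corresponding $t'$ are peaks of height $V$. Let $W$ be a maximal $1$-separated subset of them. Each of these $t$ lies within $3V/V_0$ of $W$, and the lemma follows.
\end{proof}

\subsection{Character sums}

We say that a function $g$ is \emph{admissible} if it is smooth, supported in $[-1,1]$, and satisfies $\|g^{(j)}\|_\infty\le C_j$ for a fixed sequence of constants $C_j$. Implied constants may depend on this sequence. The first lemma separates a congruence into an expected value, a principal part and a nonprincipal part.

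\begin{lemma}\label{conglem}
Let $g$ be admissible, $H\ge1$ and $q\le 2N$. For every integer $m$,
\begin{multline}\label{congeq}
\sum_{\substack{h\ne0\\ h\equiv m\ (q)}}g\Big(\frac hH\Big)=\frac Hq\int g+\Delta\big(q,(m,q)\big)\\
+\sum_{d\mid(m,q)}\frac1{\varphi(q/d)}\sum_{\substack{\chi\bmod q/d\\ \chi\ne\chi_0}}\chi(m/d)\sum_{h\in\Z}\bar\chi(h)g\Big(\frac{dh}H\Big),
\end{multline}
where $\Delta(q,d)$ does not otherwise depend on $m$, and $|\Delta(q,d)|\lessapprox\min\{d,H\}/q$.
\end{lemma}

\begin{proof}
Only $d=(m,q)$ contributes to the last sum, since $\chi(m/d)=0$ for the other $d$. For this $d$, the condition $h\equiv m\pmod q$ says that $h=dh'$ with $h'\equiv m/d\pmod{q/d}$, and $m/d$ is coprime to $q/d$. Orthogonality of characters gives \eqref{congeq} with
\[
\Delta(q,d)=\frac1{\varphi(q/d)}\sum_{\substack{h\ne0\\(h,q/d)=1}}g\Big(\frac{dh}H\Big)-\frac Hq\int g .
\]
If $d>H$ the sum vanishes, so $|\Delta(q,d)|\lesssim H/q$. If $d\le H$ we use $\sum_{h\ne0}g(h/Y)=Y\int g+O(1)$, which holds for all $Y>0$. By M\"obius inversion the sum equals
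\[
\frac Hd\,\frac{\varphi(q/d)}{q/d}\int g+O\Big(\sum_{\delta\mid q/d}1\Big).
\]
The main terms cancel, and $|\Delta(q,d)|\lessapprox d/q$.
\end{proof}

The large sieve inequality \cite[Theorem 7.13]{IK} states that for $Q\ge1$,
\begin{equation}\label{ls}
\sum_{\chi\sim Q}\Big|\sum_{a\le L}\beta_a\chi(a)\Big|^2\lesssim(Q^2+L)\sum_a|\beta_a|^2 .
\end{equation}
We need to combine it with the sums
\[
S(\chi,Y)=\sum_{h\in\Z}\bar\chi(h)g(h/Y).
\]
For nonprincipal $\chi$ these vanish if $Y<1$.

\begin{lemma}\label{charlem}
Let $g$ be admissible and $1\le Q,Y,L\le N^2$. For all complex numbers $\beta_a$,
\begin{equation}\label{twisted}
\sum_{\chi\sim Q}|S(\chi,Y)|^2\Big|\sum_{a\le L}\beta_a\chi(a)\Big|^2\lessapprox\big(Q^2Y+L\min\{Y^2,Q\}\big)\sum_a|\beta_a|^2 .
\end{equation}
Moreover
\begin{equation}\label{moments}
\sum_{\chi\sim Q}|S(\chi,Y)|^8\lessapprox Q^2Y^4,\qquad \sum_{\chi\sim Q}|S(\chi,Y)|^2\lessapprox Q^2Y .
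\end{equation}
\end{lemma}

\begin{proof}
Fix $\eta>0$ and put $K=N^\eta\min\{Y,Q/Y\}$. We claim that for primitive $\chi$ of conductor $r\in(Q,2Q]$,
\begin{equation}\label{afe}
|S(\chi,Y)|\lesssim_\eta Y^{1/2}\int_\R\Big|\sum_{n\le K}\chi(n)n^{-1/2+i\tau}\Big|\frac{d\tau}{(1+|\tau|)^2}+N^{-100}.
\end{equation}
If $G$ is a Schwartz function, then so is $y\mapsto e^{y/2}G(\pm e^y)$. Hence for $x>0$,
\begin{equation}\label{mellin}
G(\pm x)=\int_\R\kappa_\pm(\tau)x^{-1/2+i\tau}d\tau,\qquad|\kappa_\pm(\tau)|\lesssim(1+|\tau|)^{-2}.
\end{equation}
If $Y^2\le Q$, only $1\le|h|\le K$ contribute to $S(\chi,Y)$, and \eqref{afe} follows from \eqref{mellin} with $G=g$. If $Y^2>Q$, Poisson summation and the size of the Gauss sum give
\[
|S(\chi,Y)|=\frac Y{r^{1/2}}\Big|\sum_{n\ne0}\chi(n)G(nY/r)\Big|,\qquad G(\xi)=\int g(x)e^{-2\pi ix\xi}dx .
\]
The terms with $|n|>K$ contribute $O_\eta(N^{-100})$. Applying \eqref{mellin} to the rest gives \eqref{afe}.

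Multiply the polynomial in \eqref{afe} by $\sum_a\beta_a\chi(a)$. The product has length $KL$, and the squares of its coefficients sum to $\lessapprox\sum|\beta_a|^2$. By Cauchy--Schwarz in $\tau$ and \eqref{ls}, the left side of \eqref{twisted} is $\lessapprox Y(Q^2+KL)\sum|\beta_a|^2$. This proves \eqref{twisted}, since $\eta$ is arbitrary.

The fourth power of the polynomial in \eqref{afe} has length $K^4\le N^{4\eta}Q^2$, and the squares of its coefficients sum to $\lessapprox1$. So H\"older's inequality in $\tau$ and \eqref{ls} give the first bound in \eqref{moments}. The second follows from the first, as there are $O(Q^2)$ characters.
\end{proof}

\section{An operator norm estimate on sets of peaks}\label{normsec}

Fix a smooth function $\psi$ with $0\le\psi\le1$, supported in $[1/2,5]$ and equal to $1$ on $[1,4]$. For a nonempty finite set $W\subset\R$, let $\lambda=\lambda(W)$ be the smallest constant such that
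\begin{equation}\label{deflambda}
\sum_{t\in W}\Big|\sum_nz_n\psi(n/N^2)n^{it}\Big|^2\le\lambda\sum_n|z_n|^2
\end{equation}
for all complex numbers $z_n$. The next proposition shows that if $D$ is large on $W$, then no polynomial of length $N^2$ can concentrate too much on $W$.

\begin{proposition}\label{mainprop}
Let $W\subset[-2T,2T]$ be a nonempty $1$-separated set of peaks of height $V$ for $D$. Put
\[
H=100N^3/T,\qquad Z=|W|N^2/\lambda .
\]
Then
\begin{equation}\label{propeq}
\lambda V^2\lessapprox N^2V^2+T(NH)^{1/2}\,\Gamma,
\end{equation}
where
\[
\Gamma=N^{1/2}+Z^{1/2}+\min\big\{Z^{5/12}(N/H)^{1/6},\,Z^{2/5}(NH)^{1/10}\big\}.
\]
\end{proposition}

For comparison, the mean value theorem gives $\lambda V^2\lessapprox N^4\sim TNH$. The proof of Proposition \ref{mainprop} occupies Sections \ref{congsec} and \ref{proofsec}. We first draw its consequences.

\begin{proof}[Proof of Theorem \ref{mainthm} assuming Proposition \ref{mainprop}]
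Every term in \eqref{maineq} decays faster than $V^{-1}$. So by Lemma \ref{peaklem} it is enough to prove the bound \eqref{maineq} for $|W|$, with $W$ as in Proposition \ref{mainprop}.

The coefficients of $D^2$ are supported in $(N^2,4N^2]$ and are $\lessapprox1$. Applying \eqref{deflambda} to them gives $|W|V^4\lessapprox\lambda N^2$. That is,
\[
|W|\lessapprox N^2V^{-4}\lambda,\qquad Z\lessapprox N^4V^{-4}.
\]
We have $NH\sim N^4/T$ and $N/H\sim T/N^2$. Hence \eqref{propeq} gives
\[
|W|\lessapprox\frac{N^4}{V^4}+\frac{T^{1/2}N^4}{V^6}\Big(N^{1/2}+\frac{N^2}{V^2}+\min\Big\{\frac{T^{1/6}N^{4/3}}{V^{5/3}},\,\frac{N^2}{T^{1/10}V^{8/5}}\Big\}\Big),
\]
which is \eqref{maineq}. If $V\le N^{3/4}$, the first two terms of \eqref{maineq} are at most the third. If $T\le N^4V^{-2}$, so is the fourth. This gives \eqref{simpleeq}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Lpcor}]
Let $V_0=NT^{-1/8}$. The mean value theorem for $D^2$ gives $\int_0^T|D|^4\lessapprox TN^2$. So the set where $|D|\le V_0$ contributes
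\[
\lessapprox TN^2V_0^{p-4}=T^{\frac32-\frac p8}N^{p-2}.
\]
For dyadic $V$ with $V_0\le V\le\sup_{[0,T]}|D|$, the set where $V\le|D|<2V$ contributes $\lesssim V^pR(N,T,V)$. The first term of \eqref{maineq} gives $N^4V^{p-4}$. After multiplication by $V^p$ the other terms are nonincreasing in $V$, so we may evaluate them at $V_0$. Since $N^2\le T\le N^{8/3}$, we have $V_0\le N^{3/4}$ and $T\le N^4V_0^{-2}$. These terms are therefore $\lesssim T^{1/2}N^6V_0^{p-8}=TN^2V_0^{p-4}$. This proves \eqref{Lpeq}. At $T=N^{16/(12-p)}$ the right side of \eqref{Lpeq} is $\lesssim N^p$, and smaller $T$ follow by monotonicity.
\end{proof}

\section{From a weighted mean value to a congruence}\label{congsec}

From now until the end of Section \ref{proofsec}, we fix $D$, $W$, $V$, $H$ and $Z$ as in Proposition \ref{mainprop}. The variables $a$ and $q$ always run over $(N,2N]$.

\subsection{The test polynomial}

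The number $\lambda$ is the largest eigenvalue of the Hermitian matrix
\[
\Big(\sum_n\psi(n/N^2)^2n^{i(t-s)}\Big)_{t,s\in W}.
\]
Let $u$ be a corresponding eigenvector with $\sum_{t\in W}|u(t)|^2=1$. Define
\[
c_n=\psi(n/N^2)\sum_{s\in W}u(s)n^{-is},\qquad\alpha_n=\psi(n/N^2)c_n,\qquad F(t)=\sum_n\alpha_nn^{it}.
\]
Then
\begin{equation}\label{eigen}
F(t)=\lambda u(t)\quad(t\in W),\qquad\sum_n|\alpha_n|^2\le\sum_n|c_n|^2=\lambda .
\end{equation}
Write $D(t)F(t)=\sum_m\gamma_mm^{it}$, so that $\gamma_m=\sum_{ay=m}b_a\alpha_y$. These coefficients are supported in $[N^3/2,10N^3]$, and
\begin{equation}\label{gammanorm}
\sum_m|\gamma_m|^2\lessapprox N\lambda .
\end{equation}

Fix a Schwartz function $w\ge0$ with $w\ge1$ on $[-3,3]$, such that $\widehat w(\xi)=\int w(x)e^{ix\xi}dx$ is supported in $[-1,1]$. We will compare lower and upper bounds for
\begin{equation}\label{defI}
I=\int_\R w(t/T)|D(t)F(t)|^2dt=T\sum_{m,m'}\gamma_m\overline{\gamma_{m'}}\,\widehat w\Big(T\log\frac m{m'}\Big).
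\end{equation}

\begin{lemma}\label{lowerlem}
We have $V^2\lambda^2\lesssim I+\lambda$.
\end{lemma}

\begin{proof}
By \eqref{eigen}, $V^2\lambda^2\le\sum_{t\in W}|DF(t)|^2$. By \eqref{locconst} with $f=1$ and Cauchy--Schwarz, this is
\[
\lesssim\int_\R|DF(s)|^2\sum_{t\in W}|\kappa(s-t)|\,ds .
\]
The inner sum is $O(1)$ because $W$ is $1$-separated, so the range $|s|\le3T$ contributes $O(I)$. For $|s|>3T$ the inner sum is $O(|s|^{-10})$, and $|DF|^2\lesssim N^4\lambda$ everywhere. This range contributes $O(\lambda)$.
\end{proof}

\subsection{Summing out one variable}

For $\tau=(\tau_1,\tau_2,\tau_3)\in\R^3$ and an admissible function $g$, put $v(t)=\overline{u(t)}e^{i\tau_1t/T}$ and
\begin{equation}\label{defE}
E(\tau,g)=T\sum_{t\in W}v(t)\sum_q\overline{b_q}\,q^{-i(t-\tau_3)}\sum_{a,y}b_a\alpha_y(ay)^{i(t+\tau_2)}\sum_{\substack{h\ne0\\h\equiv ay\ (q)}}g\Big(\frac hH\Big).
\end{equation}

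\begin{lemma}\label{upperlem}
With a suitable absolute choice of the constants $C_j$ in the definition of admissibility,
\[
I\lessapprox TN\lambda+\sup_{\tau,\,g}\frac{|E(\tau,g)|}{(1+|\tau|)^2}.
\]
\end{lemma}

\begin{proof}
The terms $m=m'$ in \eqref{defI} contribute $\lessapprox TN\lambda$, by \eqref{gammanorm}. In the other terms write $m'=m-h$. The support of $\widehat w$ forces $|h|\le H/2$. We expand
\[
\overline{\gamma_{m'}}=\sum_{qn=m'}\overline{b_q}\,\psi(n/N^2)^2\sum_{t\in W}\overline{u(t)}\,n^{it}.
\]
Given $m$ and $q$, the integers $n$ correspond to the integers $h\equiv m\pmod q$, and
\[
n^{it}=m^{it}q^{-it}(1-h/m)^{it}.
\]
So the terms $m\ne m'$ sum to
\begin{equation}\label{offdiag}
T\sum_{t\in W}\overline{u(t)}\sum_q\overline{b_q}\,q^{-it}\sum_m\gamma_mm^{it}\sum_{\substack{0<|h|\le H\\h\equiv m\ (q)}}\Phi\Big(\frac tT,\frac m{N^3},\frac qN,\frac hH\Big).
\end{equation}
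Here, with $z=100x_4/(Tx_2)$ and $\ell=T\log(1-z)$,
\[
\Phi(x_1,x_2,x_3,x_4)=\psi\Big(\frac{x_2(1-z)}{x_3}\Big)^2e^{ix_1\ell}\,\widehat w(-\ell).
\]

On the box $[-3,3]\times[1/4,11]\times[1/2,3]\times[-1,1]$, all derivatives of $\ell$, and hence of $\Phi$, are bounded uniformly in $T$. Since $\ell=-100x_4/x_2+O(1/T)$, the function $\Phi$ vanishes there for $|x_4|\ge1/2$. We extend it by zero in $x_4$. Multiply $\Phi$ by smooth cutoffs in $x_1,x_2,x_3$ that are supported in the box and equal $1$ on $[-2,2]\times[1/2,10]\times[1,2]$. Fourier inversion in $(x_1,\log x_2,\log x_3)$ gives, at all points occurring in \eqref{offdiag},
\[
\Phi(x)=\int_{\R^3}e^{i\tau_1x_1}x_2^{i\tau_2}x_3^{i\tau_3}\,g_\tau(x_4)\,\frac{d\tau}{(1+|\tau|)^{10}}.
\]
Integration by parts shows that the functions $g_\tau$ are admissible, uniformly in $\tau$. Therefore \eqref{offdiag} is at most $\int|E(\tau,g_\tau)|(1+|\tau|)^{-10}d\tau$ in absolute value. The lemma follows.
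\end{proof}

\section{Proof of Proposition \ref{mainprop}}\label{proofsec}

Fix $\tau$ and $g$. We insert \eqref{congeq} into \eqref{defE}, with $m=ay$. The three terms of \eqref{congeq} give a decomposition
\[
E(\tau,g)=E_0+E_1+E_2 .
\]
We estimate these separately. Recall that $\sum_t|v(t)|^2=1$.

\subsection{Expected value}

\begin{lemma}\label{E0lem}
We have $|E_0|\lesssim(1+|\tau|)^2N^2V^2\lambda$.
\end{lemma}

\begin{proof}
The sums over $q$, $a$ and $y$ separate:
\[
E_0=TH\Big(\int g\Big)\sum_{t\in W}v(t)\Big(\sum_q\overline{b_q}\,q^{-1-i(t-\tau_3)}\Big)D(t+\tau_2)F(t+\tau_2).
\]
Each $t\in W$ is a peak, so $|D(t+\tau_2)|\le2V(1+|\tau|)$. By \eqref{locconst} with $f(x)=1/x$, the sum over $q$ is $\lesssim N^{-1}V(1+|\tau|)$ for the same reason. By \eqref{deflambda} with $z_n=c_nn^{i\tau_2}$, we have $\sum_{t\in W}|F(t+\tau_2)|^2\le\lambda^2$. The lemma follows from Cauchy--Schwarz and $TH/N=100N^2$.
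\end{proof}

\subsection{Factoring the sum over $a$ and $y$}

Given $d$ and $a$, write $d_1=(a,d)$, $d_2=d/d_1$ and $a=d_1a'$. Then $(a',d_2)=1$, and $d\mid ay$ if and only if $d_2\mid y$. So for every character $\chi$ and every $k\ge1$,
\begin{equation}\label{factor}
\sum_{\substack{a,y:\ d\mid ay\\(ay/d,\,k)=1}}b_a\alpha_y(ay)^{i(t+\tau_2)}\chi(ay/d)=\sum_{d_1d_2=d}A(t,\chi)B(t,\chi),
\end{equation}
where
\begin{align*}
A(t,\chi)&=\sum_{(a',d_2k)=1}b_{d_1a'}(d_1a')^{i(t+\tau_2)}\chi(a'),\\
B(t,\chi)&=\sum_{(y',k)=1}\alpha_{d_2y'}(d_2y')^{i(t+\tau_2)}\chi(y').
\end{align*}
These sums depend on $d_1$, $d_2$ and $k$, which we suppress. The sum $A$ has length at most $2N/d_1$ and coefficients bounded by $1$. The sum $B$ has length at most $5N^2/d_2$. Put
\[
\lambda_{d_2}=\sum_{d_2\mid y}|c_y|^2,\qquad X_\chi=\sum_{t\in W}|B(t,\chi)|^2 .
\]
The divisor bound and \eqref{eigen} give
\begin{equation}\label{sumlambda}
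\sum_{d_2}\lambda_{d_2}\lessapprox\lambda .
\end{equation}
As a function of $t$, $B(t,\chi)$ has the form in \eqref{deflambda}, with $z_y$ supported on multiples of $d_2$ and $|z_y|\le|c_y|$. Hence, for every single $\chi$,
\begin{equation}\label{single}
X_\chi\le\lambda\lambda_{d_2}.
\end{equation}
If $1\le Q\le2N/d_2$, then $Q^2\lesssim N^2/d_2$. Applying \eqref{ls} for each $t\in W$, we get
\begin{equation}\label{average}
\sum_{\chi\sim Q}X_\chi\lesssim\frac{|W|N^2}{d_2}\lambda_{d_2}=\frac Z{d_2}\lambda\lambda_{d_2}.
\end{equation}
We will use \eqref{single} for small conductors and \eqref{average} for large ones.

\subsection{Principal part}

\begin{lemma}\label{E1lem}
We have $|E_1|\lessapprox TNH^{1/2}\lambda$.
\end{lemma}

\begin{proof}
Write $q=dk$. The condition $(ay,q)=d$ means that $d\mid ay$ and $(ay/d,k)=1$. So \eqref{factor} applies with $\chi$ identically $1$. We have $|A|\lesssim N/d_1$ trivially, and $\sum_t|v(t)||B(t,1)|\le(\lambda\lambda_{d_2})^{1/2}$ by \eqref{single}. By Lemma \ref{conglem}, $|\Delta(q,d)|\lessapprox k^{-1}\min\{1,H/d_2\}$. Therefore
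\[
|E_1|\lessapprox T\sum_{d_1,d_2,k\le2N}\frac1k\,\frac N{d_1}\min\Big\{1,\frac H{d_2}\Big\}(\lambda\lambda_{d_2})^{1/2}.
\]
Since $\sum_{d_2}\min\{1,H/d_2\}^2\lesssim H$, the lemma follows from Cauchy--Schwarz and \eqref{sumlambda}.
\end{proof}

\subsection{Nonprincipal part}

\begin{lemma}\label{E2lem}
We have $|E_2|\lessapprox T(NH)^{1/2}\,\Gamma\lambda$.
\end{lemma}

\begin{proof}
A nonprincipal character modulo $q/d$ is induced by a primitive character $\chi$ of some conductor $r>1$. Write $q=dkr$. The induced character is $n\mapsto\chi(n)1_{(n,k)=1}$, so the sum over $a$ and $y$ is given by \eqref{factor}. By M\"obius inversion the sum over $h$ is
\[
\sum_{(h,k)=1}\bar\chi(h)g\Big(\frac{dh}H\Big)=\sum_{\delta\mid k}\mu(\delta)\bar\chi(\delta)\,S\Big(\chi,\frac H{d\delta}\Big).
\]
We split $r$ into dyadic ranges $(Q,2Q]$ and use $|b_q|\le1$ and $1/\varphi(kr)\lessapprox1/(kQ)$. This gives
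\begin{equation}\label{E2split}
|E_2|\lessapprox T\sum_{d_1,d_2,k\le2N}\ \sum_{\delta\mid k}\ \sum_{\substack{Q\text{ dyadic}\\1\le Q\le2N/(d_1d_2)}}\frac J{kQ},
\end{equation}
where, with $Y=H/(d_1d_2\delta)$,
\[
J=\sum_{t\in W}|v(t)|\sum_{\chi\sim Q}|S(\chi,Y)|\,|A(t,\chi)|\,|B(t,\chi)| .
\]
We may assume that $Y\ge1$. We claim that
\begin{equation}\label{Jclaim}
\frac JQ\lessapprox\Theta\,\Gamma,\qquad\text{where}\quad\Theta=\frac{(NH)^{1/2}(\lambda\lambda_{d_2})^{1/2}}{d_1d_2^{1/2}}.
\end{equation}
Cauchy--Schwarz and \eqref{sumlambda} give $\sum_{d_2\le2N}d_2^{-1/2}\lambda_{d_2}^{1/2}\lessapprox\lambda^{1/2}$. The sums over $d_1$, $k$, $\delta$ and $Q$ in \eqref{E2split} cost a factor $\lessapprox1$. So \eqref{Jclaim} implies the lemma. To prove \eqref{Jclaim}, we bound $J$ in two ways.

\vspace{2mm}
\noindent{\bf First bound: grouping $S$ with $A$.} By \eqref{twisted} with $L=2N/d_1$, for every $t$,
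\[
\sum_{\chi\sim Q}|S|^2|A|^2\lessapprox\frac N{d_1^2}\big(Q^2H+N\min\{H^2,Q\}\big).
\]
We apply Cauchy--Schwarz in $\chi$ and then in $t$, and use \eqref{average}. The result is
\begin{equation}\label{J1}
\frac JQ\lessapprox\Theta\,Z^{1/2}\Big(1+\min\Big\{\frac{(NH)^{1/2}}Q,\ \frac{(N/H)^{1/2}}{Q^{1/2}}\Big\}\Big).
\end{equation}

\vspace{2mm}
\noindent{\bf Second bound: grouping $S$ with $B$.} By \eqref{ls}, $\sum_{\chi\sim Q}|A|^2\lesssim(Q^2+N)N/d_1$ for every $t$. Since $S$ does not depend on $t$, Cauchy--Schwarz gives
\[
J^2\lesssim\frac{(Q^2+N)N}{d_1}\sum_{\chi\sim Q}|S|^2X_\chi .
\]
By \eqref{single} and the second moment in \eqref{moments}, the last sum is $\lessapprox Q^2Y\lambda\lambda_{d_2}$. By H\"older's inequality, the eighth moment in \eqref{moments}, \eqref{single} and \eqref{average}, it is also at most
\[
\Big(\sum_{\chi\sim Q}|S|^8\Big)^{1/4}\big(\max_\chi X_\chi\big)^{1/4}\Big(\sum_{\chi\sim Q}X_\chi\Big)^{3/4}\lessapprox Q^{1/2}YZ^{3/4}\lambda\lambda_{d_2}.
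\]
Since $Y\le H/(d_1d_2)$, we obtain
\begin{equation}\label{J2}
\frac JQ\lessapprox\Theta\Big(1+\frac{N^{1/2}}Q\Big)\min\{Q,\ Q^{1/4}Z^{3/8}\}.
\end{equation}

If $Q\le N^{1/2}$, then \eqref{J2} gives $J/Q\lessapprox\Theta N^{1/2}$. If $Q>N^{1/2}$, then \eqref{J1} and \eqref{J2} together give
\[
\frac JQ\lessapprox\Theta\Big(Z^{1/2}+\min\Big\{Q^{1/4}Z^{3/8},\ \frac{(ZN/H)^{1/2}}{Q^{1/2}},\ \frac{(ZNH)^{1/2}}Q\Big\}\Big).
\]
The geometric mean of the first two entries of the minimum, with weights $2/3$ and $1/3$, is $Z^{5/12}(N/H)^{1/6}$. The geometric mean of the first and third, with weights $4/5$ and $1/5$, is $Z^{2/5}(NH)^{1/10}$. This proves \eqref{Jclaim}.
\end{proof}

\subsection{Conclusion}

Combining Lemmas \ref{lowerlem}, \ref{upperlem}, \ref{E0lem}, \ref{E1lem} and \ref{E2lem}, we have
\[
V^2\lambda^2\lessapprox TN\lambda+N^2V^2\lambda+TNH^{1/2}\lambda+T(NH)^{1/2}\Gamma\lambda .
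\]
The first and third terms are at most the fourth, because $H\ge1$ and $\Gamma\ge N^{1/2}$. Dividing by $\lambda$ gives \eqref{propeq}. \qed

\section{Zero density estimates}\label{zdsec}

We use the following published results, in addition to \eqref{mvt} and \eqref{gm}. Ingham \cite{Ing}, Guth and Maynard \cite[Theorem 1.2]{GM}, and Bourgain \cite{Bou00} proved respectively that
\begin{equation}\label{known}
\mc N(\sigma,T)\lessapprox T^{\frac{3(1-\sigma)}{2-\sigma}},\qquad
\mc N(\sigma,T)\lessapprox T^{\frac{15(1-\sigma)}{3+5\sigma}},\qquad
\mc N(\sigma,T)\lessapprox T^{2(1-\sigma)},
\end{equation}
the last for $\sigma\ge25/32$. Jutila's large value theorem \cite{Jut}, with his parameter $k$ equal to $4$, states that
\begin{equation}\label{jutila}
R(N,T,V)\lessapprox N^2V^{-2}+TN^{7/2}V^{-11/2}+TN^{24}V^{-32}.
\end{equation}
We also use classical zero detection, in the form proved in \cite{MP} and recalled in \cite[Section 13]{GM}.

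\begin{lemma}\label{detectlem}
There are real numbers $a_n$, depending on $T$ and bounded in absolute value by the divisor function, with the following property. With $\lessapprox T^{2(1-\sigma)}$ exceptions, every zero $\rho=\beta+i\gamma$ with $\beta\ge\sigma$ and $T\le\gamma\le2T$ satisfies
\[
\Big|\sum_{N<n\le2N}a_nn^{-\rho}\Big|\ge\frac1{3\log T}
\]
for some dyadic $N\in[T^{1/100},T^{1/2}\log^2T]$.
\end{lemma}

\subsection{Reduction to large values}

Fix $\e>0$. Apply \eqref{locconst} with $f(x)=x^{-\beta}$, for which the bounds on $\kappa$ are uniform in $\beta\in[1/2,1]$. For each zero detected in Lemma \ref{detectlem} we find a point $t$ within $T^\e$ of $\gamma$ with $|\sum a_nn^{it}|\gtrsim N^\sigma/\log T$. There are $O(\log T)$ zeros with ordinate in any unit interval. We pigeonhole $N$, pass to a $1$-separated subset in an interval of length $T$, and translate. This shows that the number of detected zeros is
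\[
\lesssim_\e T^{O(\e)}R(N,T,N^\sigma T^{-\e})
\]
for some $N=T^x$ with $1/100\le x\le1/2+o(1)$. Write $R(N,T,N^\sigma T^{-\e})=T^\omega$.

For a bounded integer $j\ge1$, the $j$-th power of a polynomial \eqref{defD} is a sum of $j$ polynomials of length $\sim N^j$ with coefficients $\lessapprox1$. So we may apply each large value estimate at length $T^y$, where $y=jx$ is any bounded multiple of $x$. Omitting errors $O(\e)$ in the exponents, \eqref{mvt}, \eqref{gm} and \eqref{jutila} give
\begin{align}
\omega&\le\max\{(2-2\sigma)y,\ 1-(2\sigma-1)y\},\label{eM}\\
\omega&\le\max\{(2-2\sigma)y,\ (\tfrac{18}5-4\sigma)y,\ 1-(4\sigma-\tfrac{12}5)y\},\label{eG}\\
\omega&\le\max\{(2-2\sigma)y,\ 1-\tfrac12(11\sigma-7)y,\ 1-(32\sigma-24)y\}.\label{eJ}
\end{align}
For $1/3<y<1/2$, Theorem \ref{mainthm} gives
\begin{equation}\label{eN}
\omega\le\max\big\{(4-4\sigma)y,\ \tfrac12+(\tfrac92-6\sigma)y,\ \tfrac12+(6-8\sigma)y,\ \min\{P_1(y),P_2(y)\}\big\},
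\end{equation}
where
\[
P_1(y)=\tfrac23+\tfrac13(16-23\sigma)y,\qquad P_2(y)=\tfrac25+\tfrac15(30-38\sigma)y .
\]
After summing over dyadic ranges of $\gamma$, it is enough to bound $\omega$.

\subsection{Proof of Theorem \ref{zdthm}}

\begin{proof}[Proof of \eqref{zd1}]
By \eqref{known} we may assume $2/3\le\sigma\le11/15$. We must show that $\omega\le\omega_0:=\frac94(1-\sigma)$. Put
\[
y_0=\frac{9\sigma-5}{8\sigma-4}\in\Big[\frac34,\frac67\Big].
\]
If a multiple of $x$ lies in $[y_0,9/8]$, then \eqref{eM} gives $\omega\le\omega_0$. Suppose that none does.

\vspace{2mm}
\noindent{\bf Case 1: $x\notin(9/32,3/8)$.} Some multiple $y$ of $x$ lies in $[3/8,9/16]$. Since $2y\le9/8$, our assumption forces $3/8\le y<y_0/2\le3/7$. We use \eqref{eN}. Its first entry is at most $\omega_0$. Its second entry is at most its third, because $\sigma\le3/4$. The third is increasing in $y$, and
\[
\omega_0-\Big(\frac12+(6-8\sigma)\frac{y_0}2\Big)=\frac{(3\sigma-2)^2}{2(2\sigma-1)}\ge0 .
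\]
It remains to check the affine function $P_1$ at the two endpoints. We have
\[
\omega_0-P_1(3/8)=\tfrac5{24}(3\sigma-2)\ge0 .
\]
Also $P_1(y)\le\frac12+(6-8\sigma)y$ whenever $(4-2\sigma)y\ge1$. This holds at $y=y_0/2$, since
\[
(2-\sigma)y_0-1=\frac{3(3\sigma-2)(1-\sigma)}{8\sigma-4}\ge0 .
\]
So $\omega\le\omega_0$.

\vspace{2mm}
\noindent{\bf Case 2: $9/32<x<3/8$.} Take $y=3x$. Our assumption forces $27/32<y<y_0\le6/7$, and $y_0>27/32$ implies $\sigma>13/18$. We use \eqref{eG}. Its first entry is at most $\omega_0$. The second is at most $\frac67(\frac{18}5-4\sigma)$, which is at most $\omega_0$ for $\sigma\ge39/55$. The third is at most $1-\frac{27}{32}(4\sigma-\frac{12}5)$, which is at most $\omega_0$ for $\sigma\ge31/45$. Both conditions follow from $\sigma>13/18$.
\end{proof}

\begin{proof}[Proof of \eqref{zd2}]
By \eqref{known} we may assume $17/22\le\sigma\le25/32$. We must show that $\omega\le2-2\sigma$.

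If $x\le1/3$ or $x\ge3/8$, some multiple $y$ of $x$ lies in $[3/4,1+o(1)]$, and we use \eqref{eJ}. The first entry is acceptable. The other two are largest at $y=3/4$, where they are at most $2-2\sigma$ for $\sigma\ge13/17$ and for $\sigma\ge17/22$ respectively.

If $1/3<x<3/8$, we use \eqref{eN} with $y=x$. The first entry is acceptable. Since $\sigma>3/4$, the third entry is at most the second, and the second is at most its value $2-2\sigma$ at $y=1/3$. Finally $P_2$ is increasing, and $P_2(3/8)\le2-2\sigma$ for $\sigma\ge13/17$. As $13/17<17/22$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Corollary \ref{primecor}]
Huxley \cite{Hux72} proved that
\[
\mc N(\sigma,T)\lesssim T^{3(1-\sigma)/(3\sigma-1)}\log^{44}T\qquad\text{for }\sigma\ge3/4.
\]
We use this for $\sigma\ge7/9$, and \eqref{zd1} for $\sigma\le7/9$. For every $A>9/4$ we obtain $\mc N(\sigma,T)\lesssim_AT^{A(1-\sigma)}\log^{44}T$, uniformly in $\sigma\in[1/2,1]$. By the Hoheisel--Ingham theorem \cite[Chapter 10]{IK}, such an estimate and the Vinogradov--Korobov zero-free region give the prime number theorem in intervals of length $y\ge x^\theta$, for every $\theta>1-1/A$. Now let $A$ tend to $9/4$.
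\end{proof}

\section{Some remarks on the method}\label{discsec}

The proof uses the arithmetic of the integers, and convexity of the frequencies would not be enough. The sequence $(N+n)^2/(4N^2)$, $1\le n\le N$, is a generalized Dirichlet sequence in the sense of \cite{FGM}. The exponential sum with these frequencies and coefficients $1$ equals $N$ at every multiple of $8\pi N^2$. For $T=N^{8/3}$ this gives $\gtrsim N^{2/3}$ large values, while the right side of \eqref{maineq} with $V=N$ is $O(1)$. A periodic example of this kind is discussed in \cite[Section 7]{FGM}.

The last term of \eqref{maineq} comes only from conductors between $N^{1/2}$ and $(NH)^{1/2}$. If the pointwise bound $|S(\chi,Y)|\lessapprox Y^{1/2}$ were available, then \eqref{ls} would give $J/Q\lessapprox\Theta Z^{1/2}$ for all $Q>N^{1/2}$, and this term could be deleted.

Deleting it would not move the threshold $2/3$, which comes from conductors of size $N$. Proposition \ref{mainprop} improves on the mean value theorem only when $Z$ is smaller than $NH$. With $Z\sim N^4V^{-4}$ this means $V>T^{1/4}$, and at $T=N^{4-2\sigma}$ it means $\sigma>2/3$. In \eqref{E2split} we took absolute values in both $\chi$ and $t$. To pass $2/3$ along these lines one would have to find cancellation in one of those sums. We have not done so, and Conjecture \ref{montconj} in its full range remains open.

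\begin{thebibliography}{FGM21}

\bibitem[Bou91]{Bou91} J. Bourgain, \emph{Remarks on Montgomery's conjectures on Dirichlet sums}, Geometric Aspects of Functional Analysis (1989--90), Lecture Notes in Math. 1469, Springer, 1991, 153--165.

\bibitem[Bou00]{Bou00} J. Bourgain, \emph{On large values estimates for Dirichlet polynomials and the density hypothesis for the Riemann zeta function}, Internat. Math. Res. Notices (2000), no. 3, 133--146.

\bibitem[CGL25]{CGL} B. Chen, V. Gupta and Y. C. Li, \emph{Large value estimates for Dirichlet polynomials with characters and zero density of Dirichlet $L$-functions}, arXiv:2507.08296.

\bibitem[FGM21]{FGM} Y. Fu, L. Guth and D. Maldague, \emph{Decoupling inequalities for short generalized Dirichlet sequences}, arXiv:2104.00856.

\bibitem[Gut25]{Guth} L. Guth, \emph{Large value estimates in number theory, harmonic analysis, and computer science}, arXiv:2503.07410.

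\bibitem[GM26]{GM} L. Guth and J. Maynard, \emph{New large value estimates for Dirichlet polynomials}, Ann. of Math. (2) \textbf{203} (2026), 623--675.

\bibitem[Hux70]{Hux70} M. N. Huxley, \emph{The large sieve inequality for algebraic number fields. II}, Proc. London Math. Soc. (3) \textbf{21} (1970), 108--128.

\bibitem[Hux72]{Hux72} M. N. Huxley, \emph{On the difference between consecutive primes}, Invent. Math. \textbf{15} (1972), 164--170.

\bibitem[Ing40]{Ing} A. E. Ingham, \emph{On the estimation of $N(\sigma,T)$}, Quart. J. Math. Oxford Ser. \textbf{11} (1940), 291--292.

\bibitem[IK04]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem[Jut77]{Jut} M. Jutila, \emph{Zero-density estimates for $L$-functions}, Acta Arith. \textbf{32} (1977), 55--62.

\bibitem[MP22]{MP} J. Maynard and K. Pratt, \emph{Half-isolated zeros and zero-density estimates}, arXiv:2206.11729.

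\bibitem[Mon71]{Mon71} H. L. Montgomery, \emph{Topics in Multiplicative Number Theory}, Lecture Notes in Math. 227, Springer, 1971.

\bibitem[Mon94]{Mon94} H. L. Montgomery, \emph{Ten Lectures on the Interface Between Analytic Number Theory and Harmonic Analysis}, CBMS Regional Conf. Ser. in Math. 84, Amer. Math. Soc., 1994.

\bibitem[Ope26]{OAI} OpenAI, \emph{The quasi-Riemann hypothesis: a zero-free half-plane $\mathrm{Re}\,s>7/8$}, preprint, 2026.

\bibitem[Pin26]{Pintz} J. Pintz, \emph{A consequence of the classical Lindel\"of Hypothesis for the density of zeros of general Dirichlet series}, arXiv:2611.34587.

\end{thebibliography}

\end{document}
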